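\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{q}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Type 2 and the Bourgain $\ell_1$ index]{Type 2, the approximation
property and the Bourgain $\ell_1$ index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable Banach space $X$ of type~2 such that every
space with the approximation property which contains $X$ also contains
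$\ell_1$. Thus a separable space of nontrivial type need not embed into
a space of nontrivial type with a basis: acquiring a basis can raise the
Bourgain $\ell_1$-index from its least value beyond every countable
ordinal. We also show that a separable space which contains all
separable spaces of type~2 must contain $\ell_1$.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Zippin \cite{z} says that a Banach space with
separable dual embeds into a space with a shrinking basis, and that a
separable reflexive space embeds into a reflexive space with a basis.
Schlumprecht \cite{s} proved that this can be done without increasing the
Szlenk index. Dodos and Ferenczi \cite{df} proved that the separable
spaces whose Szlenk index is below a given countable ordinal all embed
into one space with separable dual.

For separable spaces not containing $\ell_1$ the natural measure of
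complexity is Bourgain's index $I(X)$, the supremum of the orders of the
$\ell_1$-trees on $X$ \cite{b}. Judd and Odell \cite{jo} showed that
$I(X)$ is a power of $\omega$, and that in a space with a basis it is
determined, up to a factor of $\omega$, by trees of block bases. Its
least value on infinite dimensional spaces is $\omega$. This value is
taken exactly when $X$ does not contain $\ell_1^n$'s uniformly, that is,
when $X$ has type $p$ for some $p>1$ \cite{mp}.

It is natural to ask how much the index must grow when $X$ is embedded
into a space with a basis. The first case of this is the question whether
every separable space of nontrivial type embeds into a space of
nontrivial type with a basis. We show that the answer is negative, even
if we assume the best possible type and ask only that the larger space
omit $\ell_1$.

\begin{thm}\label{main}
There is a separable Banach space $X$ of type~$2$ such that every Banach
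space which has the compact approximation property and contains an
isomorphic copy of $X$ contains an isomorphic copy of $\ell_1$.
\end{thm}

Recall that $Z$ has the \emph{compact approximation property} if its
identity is a limit of compact operators, uniformly on compact sets. No
bound on these operators is assumed, and $Z$ need not be separable.

Our second result concerns universal spaces. Odell and Schlumprecht
\cite{os}, answering a question of Bourgain, found a separable reflexive
space containing every separable superreflexive space. Dodos \cite{d}
showed that the separable spaces whose $\ell_1$-index is below a given
countable ordinal are all \emph{quotients} of one separable space not
containing $\ell_1$. For \emph{subspaces} this fails already at the index
$\omega$.

\begin{thm}\label{universal}
The space $X$ has quotients $X_\theta$, $\theta\in\{0,1\}^{\N}$, such
that a separable Banach space not containing $\ell_1$ contains copies of
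$X_\theta$ for at most countably many $\theta$. In particular, a
separable Banach space which contains every separable space of type~$2$
contains $\ell_1$.
\end{thm}

In the language of Argyros and Dodos \cite{ad}, the spaces of type~2
already witness that the class of spaces not containing $\ell_1$ is not
strongly bounded. The usual argument, which exhibits subspaces of
unbounded index, cannot give this, since $I(X_\theta)=\omega$ for all
$\theta$.

By Zippin's theorem $X$ cannot be reflexive. Nonreflexive spaces of
type~2 were first constructed by James \cite{j}. Our starting point is the
later construction of Pisier and Xu \cite{px}, which we adapt to trees in
Section~\ref{prelim}. In Section~\ref{coded} we define two families of
functions on a Cantor set by means of polynomial codes, used as in
Shamir's secret sharing scheme \cite{sh}. The main step, in
Section~\ref{norm}, is to place these functions in the unit ball of a
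space of type~2. The idea of using a nonlinear lifting there comes from
the twisted sums of Enflo, Lindenstrauss and Pisier \cite{elp} and of
Kalton and Peck \cite{kp}. The theorems are proved in
Section~\ref{proofs} by a trace argument in the manner of Enflo \cite{e}.
In the last section we show that finite cotype, unlike type, can always
be retained.

\section{Preliminaries on trees}\label{prelim}

All spaces are real, and $(\e_i)$ denotes a sequence of independent
random signs. A norm has \emph{type~2} if
$\E\|\sum\e_ix_i\|\le C(\sum\|x_i\|^2)^{1/2}$ for all finite sequences
$(x_i)$. By Kahane's inequality the first moment may be replaced by any
other. Since the left side is convex in each $x_i$, we have the
following.

\begin{fact}\label{gauge}
Let $W$ be a symmetric, uniformly bounded set of functions, and let
$\|\cdot\|$ be the gauge of its convex hull, defined on the span of $W$.
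If $\E\|\sum\e_ia_iw_i\|\le C$ whenever $w_i\in W$ and $\sum a_i^2\le1$,
then $\|\cdot\|$ is a norm of type~$2$ which dominates a multiple of the
supremum norm.
\end{fact}

\begin{defn} Forests and step functions\end{defn}

A \emph{forest} is a partially ordered set $\Lambda$ in which each set
$\dn P=\{Q:Q\le P\}$ is linearly ordered, and any two elements with a
common lower bound have a greatest one, their \emph{meet}. Every linearly
ordered set is a forest. We call $N\subset\Lambda$ \emph{closed} if it is
finite and closed under meets. Any $n$ elements lie in a closed set of at
most $2n$ elements.

Let $B$ be a normed space. A \emph{step function of length $\le n$} is a
sum of at most $n$ functions $\one_{\dn P}\,b$, with $P\in\Lambda$ and
$b\in B$. For $N$ closed, $\cS(N)$ is the space of those step functions
which use only nodes $P\in N$. The segments
\[ J_P=\dn P\setminus\bigcup\{\dn Q:Q\in N,\ Q<P\}\qquad(P\in N) \]
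are disjoint, and $\cS(N)$ consists of the functions which are constant
on each $J_P$ and vanish elsewhere. Each $\one_{J_P}$ is either
$\one_{\dn P}$ or a difference $\one_{\dn P}-\one_{\dn Q}$ with $Q\in N$.

For $N$ finite let $P^N$ be the largest element of $N\cap\dn P$; if there
is none we put $\dn P^N=\emptyset$. For $N$ closed let
$\rho_N\varphi(Q)=\varphi(Q')$, where $Q'$ is the least element of $N$
with $Q'\ge Q$, and $\rho_N\varphi(Q)=0$ if there is no such element. The
map $\rho_N$ is linear, does not increase the supremum norm, and sends
$\one_{\dn P}\,b$ to $\one_{\dn P^N}\,b$.

\begin{lem}\label{round}
Let $(P_i)$ be a finite family in a forest, with weights $p_i\ge0$,
$\sum p_i\le1$, and let $0<\delta\le1$. There is a closed set $N$ with
$|N|\le2/\delta$ such that the segments $I_i=\dn P_i\setminus\dn P_i^N$
satisfy $\sum_ip_i\one_{I_i}\le\delta$.
\end{lem}

\begin{proof}
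For any finite $N$ call $\sum_ip_i\one_{I_i}(Q)$ the load of $Q$. Loads
do not increase when $N$ grows. Fix a closed set $F$ containing all the
$P_i$. If $Q$ has positive load, then the meet of the $P_i$ with
$Q\in I_i$ belongs to $F$ and has at least the same load. So it is enough
to control the loads on $F$.

Start with $N=\emptyset$. As long as some element of $F$ has load greater
than $\delta$, add a maximal such element $Q$ to $N$. The segments which
contained $Q$ now lie strictly above $Q$, so by maximality they contain
no element added later. Their total weight exceeds $\delta$. Hence there
are at most $1/\delta$ steps. Finally, close $N$ under meets.
\end{proof}

For $0<\alpha\le1/4$ and a step function $\varphi$ put
\[ [\varphi]_\alpha=\inf\Bigl(\sum_{m\ge0}4^{\alpha m}
   \|\varphi_m\|_\infty^2\Bigr)^{1/2}, \]
the infimum being over finite decompositions $\varphi=\sum\varphi_m$ with
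$\varphi_m$ of length $\le2^m$. This dominates a multiple of
$\|\varphi\|_\infty$, and
$[\varphi]_\alpha\le(2n)^\alpha\|\varphi\|_\infty$ if $\varphi$ has
length $\le n$. If $b_r\ge0$ are integers with $\sum2^{-b_r}\le1$, then
shifting a decomposition of $\psi_r$ by $b_r$ places and adding gives
\begin{equation}\label{subadd}
 \Bigl[\sum_r\psi_r\Bigr]_\alpha\le\sum_r2^{\alpha b_r}[\psi_r]_\alpha .
\end{equation}
For a linearly ordered set the next lemma is essentially due to Pisier
and Xu \cite{px}.

\begin{lem}\label{px}
If $B$ has type~$2$, then all $B$-valued step functions satisfy
$\E[\sum\e_i\varphi_i]_\alpha\le C(\sum[\varphi_i]_\alpha^2)^{1/2}$,
where $C$ depends only on $\alpha$ and $B$.
\end{lem}

\begin{proof}
Take decompositions $\varphi_i=\sum_m\varphi_{i,m}$, and put
$a_{i,m}=\|\varphi_{i,m}\|_\infty$ and $a_m^2=\sum_ia_{i,m}^2$. Fix $m$
with $a_m>0$. Give each node used in $\varphi_{i,m}$ the weight
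$2^{-m}a_{i,m}^2/a_m^2$. For $l\ge0$ let $N_l$ be given by
Lemma~\ref{round} with $\delta=2^{-m-l}$, and write $\rho_l=\rho_{N_l}$,
$\rho_{-1}=0$. At a node $Q$, the indices $i$ with
$\rho_l\varphi_{i,m}(Q)\ne\varphi_{i,m}(Q)$ satisfy
$\sum a_{i,m}^2\le2^{-l}a_m^2$. Therefore
\[ \sum_i\|(\varphi_{i,m}-\rho_l\varphi_{i,m})(Q)\|^2\le4\cdot2^{-l}a_m^2
   \qquad(l\ge-1), \]
and $\rho_l\varphi_{i,m}=\varphi_{i,m}$ for large $l$.

Let $v_{m,l}=\sum_i\e_i(\rho_l-\rho_{l-1})\varphi_{i,m}$. It belongs to
$\cS(N)$ for a closed set $N$, independent of the signs, with at most
$n=2^{m+l+3}$ elements. Put $r=2/\alpha$ and
$\gamma_{m,l}=(n^{-1}\sum_{P\in N}\|v_{m,l}(P)\|^r)^{1/r}$. Since $B$ has
type~2,
\[ \E\gamma_{m,l}^2\le(\E\gamma_{m,l}^r)^{2/r}\le C2^{-l}a_m^2 . \]
Rank the segments $J_P$ by decreasing $\|v_{m,l}(P)\|$. For
$0\le s\le m+l+3$ let $v_{m,l,s}$ be the restriction of $v_{m,l}$ to the
segments with rank in $(2^{-s-1}n,2^{-s}n]$, and let $v_{m,l,s}=0$ for
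larger $s$. This function has length $\le2^{m+l+4-s}$ and supremum at
most $2^{(s+1)\alpha/2}\gamma_{m,l}$. Hence
$\psi_{l,s}=\sum_mv_{m,l,s}$ satisfies
\[ \E[\psi_{l,s}]_\alpha^2\le C2^{(2\alpha-1)l}\,2^{-\alpha s}
   \sum_m4^{\alpha m}a_m^2 . \]
Now $\sum\e_i\varphi_i=\sum_{l,s}\psi_{l,s}$. Apply \eqref{subadd} with
$b_{l,s}=\lceil\log_2(4(l+1)^2(s+1)^2)\rceil$ and sum over $l$ and $s$.
\end{proof}

Let $V_\alpha(\Lambda,B)$ be the space of step functions, normed by the
gauge of the convex hull of $\{\varphi:[\varphi]_\alpha\le1\}$. By
Fact~\ref{gauge} it has type~2 whenever $B$ does.

\section{Coded trees}\label{coded}

For $n\ge1$ let $F_n$ be the field with $q_n=2^{3^n}$ elements, and put
\[ A_n=F_n\times\{0,1\}\times\{0,1\},\qquad T_n=A_1\times\dots\times A_n,
   \qquad \Delta=\prod_{n\ge1}A_n , \]
with $T_0=\{\emptyset\}$. We write $k|n$ for the first $n$ terms of a
sequence $k$. For $t\in T_n$ let $x_t\in C(\Delta)$ be the indicator of
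the cylinder $[t]=\{k:k|n=t\}$. For $\theta\in\{0,1\}^{\N}$ let
$A_n^\theta=F_n\times\{0,1\}\times\{\theta_n\}$, let
$\Delta_\theta=\prod A_n^\theta$, and let $\mu_\theta$ be the product of
the uniform probabilities on the $A_n^\theta$. As $|T_{n-1}|\le q_n$, we
may fix injections $\nu_n:T_{n-1}\to F_n$.

We shall build subtrees of $\bigcup T_n$ two levels at a time. On the
first of these levels the letters are the values of a polynomial. On the
second all nodes receive the same letter, which is encoded in that
polynomial. Two such subtrees cannot differ at the second level without
being almost disjoint at the first. On the other hand, two of the
coefficients are left free, so that any two nodes reveal nothing about
what is encoded.

\begin{defn}\label{code} The polynomials $\cP_n$\end{defn}

We define sets $\cP_n$ by induction. Each $P\in\cP_n$ carries an integer
$j(P)\ge0$, a character $\chi_P$ of the group $\{0,1\}^{j(P)}$, and
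distinct nodes $t^+(P,\sigma)\in T_{n+1}$, $\sigma\in\{0,1\}^{j(P)}$. To
begin, let $\cP_{-1}=T_0$ and $\cP_0=T_1$, with $j(P)=0$ and
$t^+(P,\emptyset)=P$.

For $n\ge1$ a \emph{message} is a tuple $M=(R,j,\chi,\eta,\iota,c)$, where
$R\in\cP_{n-2}$, $\eta,\iota\in\{0,1\}$, $c\in A_{n+1}$, and either
$(j,\chi)=(j(R),\chi_R)$, or $j=j(R)+1$ and $\chi$ is any character of
$\{0,1\}^j$. Inductively $j\le n$, so there are at most
$2^{n+5}|\cP_{n-2}|q_n^3$ messages. This is at most $q_n^5$. Indeed, for
$n=1$ we have $2^6=q_1^2$. For $n\ge2$ we have $2^{n+5}\le q_n$ and
$|\cP_{n-2}|\le q_n$, because $|\cP_0|=32$ and, by the definition which
follows, $|\cP_{n-2}|\le q_{n-2}^7$ when $n\ge3$.

Assign to distinct messages $M$ distinct polynomials $H_M$ in the
$F_n$-span of $s^2,\dots,s^6$, and let $\cP_n$ consist of all
\[ P(s)=H_M(s)+as+b\qquad(a,b\in F_n). \]
The polynomial $P$ determines its message. We say that $P$ has
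\emph{level} $n$ and \emph{predecessor} $R$, and we put $j(P)=j$,
$\chi_P=\chi$, $c(P)=c$. For $\sigma\in\{0,1\}^j$ let
$v=t^+(R,\sigma|j(R))$ and
\[ t(P,\sigma)=v^\frown\bigl(P(\nu_n(v)),\eta',\iota\bigr),\qquad
   t^+(P,\sigma)=t(P,\sigma)^\frown c , \]
where $\eta'=\eta$ if $j=j(R)$, and $\eta'=\eta+\sigma_j\pmod2$
otherwise. Distinct $\sigma$ give distinct nodes.

Let $\Gamma(P)=\{t(P,\sigma):\sigma\in\{0,1\}^{j(P)}\}$. A nonzero
polynomial of degree at most six has at most six roots, and each $v$ has
at most two successors in $\Gamma(P)$. Thus
\begin{equation}\label{twelve}
 |\Gamma(P)\cap\Gamma(P')|\le12\qquad(P\ne P'\text{ in }\cP_n).
\end{equation}

\begin{defn} The forests $\Lambda_1$ and $\Lambda_2$\end{defn}

For $e\in\{1,2\}$ let $\Lambda_e$ be the disjoint union of
$\cP_e,\cP_{e+2},\dots$. Put $Q\le P$ if $Q$ is $P$ or an iterated
predecessor of $P$, and $j(Q)=j(P)$. In that case also $\chi_Q=\chi_P$.
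This makes $\Lambda_e$ a forest in which each $\dn P$ is finite. For
$Q\in\Lambda_e$, $\sigma\in\{0,1\}^{j(Q)}$ and a real step function
$\varphi$ on $\Lambda_e$, put
\[ g_{Q,\sigma}=\chi_Q(\sigma)\bigl(x_{t(Q,\sigma)}-x_{t^+(Q,\sigma)}\bigr),
 \qquad G\varphi=\sum_{Q,\sigma}\varphi(Q)g_{Q,\sigma},\qquad
 f_P=G\one_{\dn P}. \]
For fixed $Q$ the $g_{Q,\sigma}$ have disjoint supports. If $I$ is an
interval of some $\dn P$, we call $\sum_{Q\in I}g_{Q,\sigma}$ a
\emph{strand}. So $f_P$ is a sum of $2^{j(P)}$ strands. The next lemma
says that boundedly many of them account for its overlap with any other
$f_{P'}$, apart from the terms the two have in common.

\begin{lem}\label{mark}
For $P,P'\in\Lambda_e$ there are sets $D(P,P')\subset\{0,1\}^{j(P)}$ of
at most $12$ elements, with $D(P,P)=\emptyset$, such that the following
holds. If $Q\le P$, $Q'\le P'$, $Q\ne Q'$, and the supports of
$g_{Q,\sigma}$ and $g_{Q',\sigma'}$ meet, then $\sigma\in D(P,P')$ or
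$\sigma'\in D(P',P)$.
\end{lem}

\begin{proof}
List $P$ and all its iterated predecessors by level as $(P_n)$, and do
the same for $P'$. Let $n$ be least such that $P_n\in\dn P$, $P'_n$ is
defined, and $P_n\ne P'_n$. Put
$D(P,P')=\{\sigma:t(P_n,\sigma)\in\Gamma(P'_n)\}$, or $D(P,P')=\emptyset$
if there is no such $n$. The bound follows from \eqref{twelve}.

Let $k$ lie in both supports. By symmetry we may assume that $Q=P_d$ and
$Q'=P'_{d'}$ with $d\le d'$. Since $k|d'\in\Gamma(Q')$, we have
$k|m\in\Gamma(P'_m)$ for all $m\le d'$ of parity $e$, $m\ge1$. If
$P'_d=Q$, then $d<d'$ and so $k_{d+1}=c(Q)$, which contradicts
$g_{Q,\sigma}(k)\ne0$. Thus $n$ exists and $n\le d$. Hence
$t(P_n,\sigma)=k|n\in\Gamma(P'_n)$.
\end{proof}

We next show that averaging the $f_P$ recovers every second term of the
telescoping series $\sum(x_{k|n}-x_{k|n+1})$. Characters of $\{0,1\}^j$
are regarded as functions on $\{0,1\}^{\N}$.

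\begin{lem}\label{random}
Let $\theta\in\{0,1\}^{\N}$, $e\in\{1,2\}$, and let $(n_j)_{j\ge1}$ be
positive integers with $n_{j+1}\ge n_j+2$. Put
\[ y_j^e(k)=\sum_{\substack{n_j\le n<n_{j+1}\\ n\equiv e\ (2)}}
   (x_{k|n}-x_{k|n+1})\qquad(k\in\Delta). \]
On some probability space there are a random continuous map
$\kappa:\{0,1\}^{\N}\to\Delta_\theta$, uniformly distributed characters
$\chi_j$ of $\{0,1\}^j$, and finitely valued random elements $f_j$ of
$\{f_P:P\in\Lambda_e\}$, with the following property. If $\sigma$ is
uniform on $\{0,1\}^{\N}$ and independent of these, then $\kappa(\sigma)$
has law $\mu_\theta$, and
\begin{equation}\label{average}
 \E\bigl[h(\kappa(\sigma))\chi_j(\sigma)f_j\bigr]
 =\int h(k)\,y_j^e(k)\,d\mu_\theta(k)\qquad(h\in L_\infty(\mu_\theta)).
\end{equation}
\end{lem}

\begin{proof}
Put $j(n)=j$ for $n_j\le n<n_{j+1}$, and $j(n)=0$ for $n<n_1$. Choose
independently and uniformly the characters $\chi_j$, an element
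$P_0\in A_1^\theta$ if $e=2$, and, for $n=e,e+2,\dots$, elements
$\eta_n\in\{0,1\}$, $c_{n+1}\in A_{n+1}^\theta$ and $a_n,b_n\in F_n$. If
$e=1$ let $P_{-1}=\emptyset$. Define
\[ P_n=H_{M_n}+a_ns+b_n,\qquad
   M_n=(P_{n-2},j(n),\chi_{j(n)},\eta_n,\theta_n,c_{n+1}). \]
This is a message, since $j(n)\le j(n-2)+1$. Let $\kappa(\sigma)$ be the
branch through the nodes $t(P_n,\sigma|j(n))$. Let $f_j=f_{P_n}$, where
$n$ is the last level of parity $e$ below $n_{j+1}$.

Fix $\sigma,\tau\in\{0,1\}^{\N}$. Condition on all the $\chi_j$ and on
the choices made before step $n$. The nodes $\kappa(\sigma)|(n-1)$ and
$\kappa(\tau)|(n-1)$ are then known, and they coincide exactly when
$\sigma|j(n-2)=\tau|j(n-2)$. Whatever $\eta_n$ and $c_{n+1}$ are, the
term $a_ns+b_n$ makes the pair of field coordinates of the two $n$th
letters uniform on the diagonal of $F_n^2$ in that case, and uniform on
$F_n^2$ otherwise. So the conditional joint law of the letters of the two
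branches at levels $n$ and $n+1$ does not depend on the conditioning, and
each of its two marginals is uniform on $A_n^\theta\times A_{n+1}^\theta$.
It follows that $\kappa(\sigma)$ has law $\mu_\theta$, and that the pair
$(\kappa(\sigma),\kappa(\tau))$ is independent of $(\chi_j)$.

For fixed $\sigma$ we have
$f_j=\sum_\tau\chi_j(\tau)y_j^e(\kappa(\tau))$, the sum being over the
$2^j$ sequences $\tau$ which agree with $\sigma$ after the $j$th term.
Since $\E\chi_j(\sigma)\chi_j(\tau)=0$ for such $\tau\ne\sigma$,
independence leaves only the term $\tau=\sigma$ on the left of
\eqref{average}. Now integrate over $\sigma$.
\end{proof}

\section{A norm of type 2}\label{norm}

\begin{prop}\label{space}
There is a norm of type~$2$ on the span of the functions $x_t$ such that,
for some constant $C$,
\begin{itemize}
\item[(i)] $\|f\|_\infty\le C\|f\|$ for every $f$;
\item[(ii)] $\|f_P\|\le1$ for every $P\in\Lambda_1\cup\Lambda_2$;
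\item[(iii)] $\|f\|\le C\sqrt n\,\|f\|_\infty$ if $f$ is a linear
combination of $n$ of the $x_t$.
\end{itemize}
\end{prop}

One would like to transport the norm of $V_{1/4}(\Lambda_e,\R)$ by $G$,
but too many of the $g_{Q,\sigma}$ can overlap at one point for (i) to
hold. We therefore delete the overlaps. This destroys linearity, but the
error is made of strands, and it will be absorbed by a second norm of
type~2 with a much smaller exponent. We begin with that norm. Until the
end of Lemma~\ref{twist}, $C$ denotes absolute constants.

Order each $A_n$ linearly. Let $\le_1$ be the lexicographic order on
$\Delta$, and let $\le_2$ be the lexicographic order obtained after
reversing the order of $A_n$ for odd $n$. A \emph{quadrant} is the
indicator of a set $\{k:k\le_1a,\ k\le_2b\}$. Let $\cY$ be the span of
the quadrants. The corners of $n$ quadrants divide each order into at
most $n+1$ intervals. So they divide $\Delta$ into at most $(n+1)^2$
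\emph{cells}, on each of which these quadrants are constant.

\begin{lem}\label{quad}
Each $x_t$ and each strand is a signed sum of at most six quadrants. For
$0<\beta\le1/4$ there is a norm $|\cdot|_\beta$ of type~$2$ on $\cY$,
dominating a multiple of the supremum norm, such that
\begin{equation}\label{bern}
 |f|_\beta\le(2n)^{2\beta}\|f\|_\infty
\end{equation}
whenever $f$ is a linear combination of $n$ quadrants.
\end{lem}

\begin{proof}
A clopen $\le_1$-interval, such as a cylinder, is an initial segment
$\{k\le_1a\}$ or a difference of two such. This deals with $x_t$. Up to
sign, a strand is $\sum_{n=m,m+2,\dots,m'}(x_{a|n}-x_{a|n+1})$ for some
$a\in\Delta$. The set $[a|m]\setminus[a|m'+1]$ consists of two clopen
$\le_1$-intervals, one on each side of $a$. The two orders agree on a
pair $k\ne a$ exactly when the first difference occurs at an even level.
So the support of the strand is obtained by intersecting one of these
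intervals with $\{k\le_2a\}$ and the other with its complement. This uses
at most $2+4$ quadrants.

The space $V_\beta\bigl((\Delta,\le_1),V_\beta((\Delta,\le_2),\R)\bigr)$
has type~2 and consists of functions on $\Delta\times\Delta$. Restriction
to the diagonal maps it onto $\cY$; let $|\cdot|_\beta$ be the quotient
norm. A combination $f$ of $n$ quadrants is constant on each cell. Extend
it by that constant to the corresponding product of two intervals, and by
zero to the products which miss the diagonal. The extension is a step
function of length $\le n$ whose values are step functions of length
$\le n$, bounded by $\|f\|_\infty$. This gives \eqref{bern}.
\end{proof}

Fix $e$ and write $\Lambda=\Lambda_e$. We consider pairs $(f,\varphi)$,
where $f\in\cY$ and $\varphi$ is a real step function on $\Lambda$, and
regard them as functions on the disjoint union of $\Delta$ and $\Lambda$.
The pairs $(f_P,\one_{\dn P})$ are \emph{generators of the first kind}.
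The pairs $(q,0)$, with $q$ a quadrant, are \emph{generators of the
second kind}.

Let $N\subset\Lambda$ be closed. Call $(Q,\sigma)$ \emph{marked} if
$Q\le P$ and $\sigma\in D(P,P')$ for some $P,P'\in N$. Define
\[ G_N\varphi=\sum_{(Q,\sigma)\text{ not marked}}\varphi(Q)g_{Q,\sigma}
   \qquad(\varphi\in\cS(N)). \]

\begin{lem}\label{trunc}
Let $N$ be closed, $|N|\le n$, and $\varphi\in\cS(N)$.
\begin{itemize}
\item[(i)] $\|G_N\varphi\|_\infty\le\|\varphi\|_\infty$.
\item[(ii)] $G\varphi-G_N\varphi$ is a combination of at most $72n^3$
quadrants, from a list depending only on $N$. The pair
$(G_N\varphi,\varphi)$ is a combination of at most $74n^3$ generators
with coefficients bounded by $\|\varphi\|_\infty$.
\item[(iii)] On the span of any $n$ generators, the points of $\Delta$
and $\Lambda$ induce at most $Cn^7$ distinct linear functionals.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma~\ref{mark}, the unmarked $g_{Q,\sigma}$ with
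$Q\in\bigcup_{P\in N}\dn P$ have disjoint supports. So for each
$k\in\Delta$ the functional $\varphi\mapsto G_N\varphi(k)$ is zero or is
$\varphi\mapsto\pm\varphi(P)$ for some $P\in N$. This proves (i).

On each segment $J_P$ the function $\varphi$ and the set of marked
$\sigma$ are constant, and the latter has at most $12n^2$ elements. Hence
$G\varphi-G_N\varphi$ is a combination of at most $12n^3$ fixed strands,
with coefficients bounded by $\|\varphi\|_\infty$. Also
$(G\varphi,\varphi)=\sum_{P\in N}\varphi(P)(G\one_{J_P},\one_{J_P})$,
which uses at most $2n$ generators. This proves (ii).

For (iii), let $N'$ be a closed set of at most $2n$ nodes containing
those which index the given generators of the first kind. If $(f,\psi)$
is in the span, then $\psi\in\cS(N')$, and $f-G_{N'}\psi$ is a
combination of $Cn^3$ fixed quadrants. Its value at $k$ depends only on
which of $Cn^6$ cells contains $k$. There are at most $4n+1$ functionals
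$\psi\mapsto G_{N'}\psi(k)$, and at most $2n+1$ functionals
$\psi\mapsto\psi(Q)$.
\end{proof}

The next lemma approximates arbitrarily many pairs at once. Its point is
that the number of generators needed does not depend on the number of
pairs.

\begin{lem}\label{approx}
Let $0<\delta\le1$, $r\ge1$, and let $(\xi_i)$ be a finite family of
pairs. Suppose that $\xi_i$ is a combination of at most $r$ generators
with coefficients bounded by $a_i$, where $\sum a_i^2\le1$. Then there
are pairs $\xi_i'$, all in the span of one set of at most
$C(r/\delta)^C$ generators, with $\sum_i|\xi_i-\xi_i'|^2\le C\delta$
pointwise.
\end{lem}

\begin{proof}
It suffices to prove the following: given generators $w_i$ and weights
$p_i>0$ with $\sum p_i\le1$, there are $w_i'$ in the span of
$C\delta^{-C}$ generators such that
\begin{equation}\label{single}
 \sum_ip_i|w_i-w_i'|^2\le C\delta .
\end{equation}
Indeed, give each generator occurring in $\xi_i$ the weight $a_i^2/r$,
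use \eqref{single} with $\delta/r^2$ for $\delta$, and apply the
Cauchy--Schwarz inequality. We may treat the two kinds separately.

For the second kind, apply Lemma~\ref{round} to the corners in each of
the two orders, obtaining sets $N$ and $N'$. Replace the corners $a,b$ by
$a^N,b^{N'}$, and the quadrant by zero if one of these is undefined. At
most $4/\delta^2$ quadrants result, and the sum in \eqref{single} is at
most $2\delta$. In particular the lemma holds when only quadrants occur.

Now let $w_i=(f_{P_i},\one_{\dn P_i})$, and take $N$ and $I_i$ from
Lemma~\ref{round}. Say that $\sigma$ is \emph{heavy for $i$} if
\[ \sum\{p_h:\sigma\in D(P_i,P_h)\}>\delta . \]
At most $12/\delta$ indices $\sigma$ are heavy for $i$. Let $y_i$ and
$z_i$ be the sums of the strands $\sum_{Q\in I_i}g_{Q,\sigma}$ over the
heavy $\sigma$ and over the remaining $\sigma$, respectively. Then
\[ w_i=(G\one_{\dn P_i^N},\one_{\dn P_i^N})+(y_i,0)+(z_i,\one_{I_i}). \]
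The first terms use at most $2/\delta$ generators altogether, and we keep
them. Each $y_i$ is a signed sum of at most $72/\delta$ quadrants, so the
second terms can be approximated by the case already proved, applied to
$(\sqrt{p_i}\,y_i,0)$. We claim that the third terms may be discarded. On
$\Lambda$ this is the inequality $\sum p_i\one_{I_i}\le\delta$.

Fix $k\in\Delta$, and put $H=\{i:z_i(k)\ne0\}$ and $p=\sum_{i\in H}p_i$.
The terms of $z_i$ have disjoint supports, because $D(P_i,P_i)=\emptyset$.
So for $i\in H$ we have $z_i(k)=g_{Q_i,\sigma_i}(k)=\pm1$, where
$Q_i\in I_i$ and $\sigma_i$ is not heavy for $i$. By Lemma~\ref{mark},
each $(i,h)\in H^2$ satisfies
\[ Q_i\in I_h,\qquad\text{or}\qquad\sigma_i\in D(P_i,P_h),
   \qquad\text{or}\qquad\sigma_h\in D(P_h,P_i). \]
The sum of $p_ip_h$ over the pairs satisfying any one of these conditions
is at most $\delta p$. Hence $p^2\le3\delta p$, and
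$\sum p_iz_i(k)^2=p\le3\delta$.
\end{proof}

\begin{defn} Lifts\end{defn}

A \emph{lift} is a finite sum $\xi=\sum_{m\ge0}(G_{N_m}\varphi_m,\varphi_m)$,
where $N_m$ is closed, $|N_m|\le2^{m+1}$ and $\varphi_m\in\cS(N_m)$. Its
\emph{cost} is $\lambda=(\sum2^{m/2}\|\varphi_m\|_\infty^2)^{1/2}$. Its
second coordinate $\varphi$ satisfies $[\varphi]_{1/4}\le2\lambda$.
Conversely, each step function $\varphi$ is the second coordinate of a
lift of cost at most $2[\varphi]_{1/4}$.

For $l\ge0$ let $\xi[l]$ be the sum of the terms with $m<4l$. By
Lemma~\ref{trunc}, $\xi[l]$ is a combination of at most $C2^{12l}$
generators with coefficients bounded by $\lambda$, and
\begin{equation}\label{tail}
 \|\xi-\xi[l]\|_\infty\le C2^{-l}\lambda .
\end{equation}

\begin{lem}\label{twist}
There is an absolute constant $\beta\in(0,1/4]$ with the following
property. Let $\xi_i$ be finitely many lifts whose costs satisfy
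$\sum\lambda_i^2\le1$. Then for each choice of signs we can write
$\sum\e_i\xi_i=\tilde\xi+(y,0)$, where $\tilde\xi$ is a lift of cost
$\lambda$ and $y\in\cY$, so that $\E\lambda+\E|y|_\beta\le C$.
\end{lem}

\begin{proof}
Put $\xi=\sum\e_i\xi_i$. By Lemma~\ref{px} we can choose lifts
$\tilde\xi$ having the same second coordinate as $\xi$, with
$\E\lambda\le C$. This defines $y$. We shall approximate $y$ by
combinations of quadrants at a polynomial rate.

For $l\ge1$ apply Lemma~\ref{approx} to the pairs $\xi_i[l]$, with
$\delta=4^{-l}$. Together with \eqref{tail} this gives pairs $\xi_i^l$,
in the span of one set of $2^{Cl}$ generators, such that pointwise
\[ \sum_i|\xi_i-\xi_i^l|^2\le C4^{-l} . \]
The same inequality holds for $l=0$ with $\xi_i^0=0$. Put
$\xi^l=\sum\e_i\xi_i^l$, so that $\xi^l\to\xi$ uniformly. By
Lemma~\ref{trunc}(iii), $\|\xi^{l+1}-\xi^l\|_\infty$ is the maximum
modulus of at most $2^{C(l+1)}$ Rademacher sums, each of variance at most
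$C4^{-l}$. By the usual subgaussian estimate its mean is at most
$C\sqrt{l+1}\,2^{-l}$. Summing, and using \eqref{tail} for $\tilde\xi$,
we find that
\[ d_l=\|\xi-\xi^l\|_\infty+\|\tilde\xi-\tilde\xi[l]\|_\infty
   \qquad\text{satisfies}\qquad \E d_l\le C2^{-l/2}. \]

For $l\ge1$ write $\xi^l-\tilde\xi[l]=(f,\psi)$. This pair is a
combination of $2^{Cl}$ generators, and it is within $d_l$ of $(y,0)$. In
particular $\|\psi\|_\infty\le d_l$. Let $N$ be the closure under meets
of the nodes indexing those of the first kind, and put $y^l=f-G_N\psi$.
Also put $y^0=0$. By Lemma~\ref{trunc}, $y^l$ is a combination of at most
$2^{C_0l}$ quadrants, where $C_0\ge1$ is absolute, and
$\|y-y^l\|_\infty\le2d_l$.

Nothing so far has involved $\beta$. Take $\beta=1/(8C_0)$. By
\eqref{bern},
\[ |y^{l+1}-y^l|_\beta\le C2^{l/4}(d_l+d_{l+1}). \]
There are only finitely many choices of signs, so $2^{l/4}d_l\to0$ for
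each of them. Since $y\in\cY$, \eqref{bern} then also gives
$|y-y^l|_\beta\to0$. Therefore
$\E|y|_\beta\le C\sum_l2^{l/4}2^{-l/2}\le C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{space}]
For $e=1,2$ let $W_e$ be the set of first coordinates of the lifts over
$\Lambda_e$ of cost at most one. Let $W_0$ be the unit ball of
$|\cdot|_\beta$, with $\beta$ from Lemma~\ref{twist}. The set
$W=W_0\cup W_1\cup W_2\subset\cY$ is symmetric, and it is uniformly
bounded by Lemma~\ref{quad} and \eqref{tail}. Let $\|\cdot\|$ be the
gauge of its convex hull.

To verify the hypothesis of Fact~\ref{gauge}, split the sum into three
parts. Lemma~\ref{quad} bounds the part from $W_0$, and Lemma~\ref{twist}
bounds each of the other two. So the norm has type~2 and satisfies (i).
Since $D(P,P)=\emptyset$, we have $f_P=G_{\{P\}}\one_{\dn P}\in W$, which
is (ii). Finally (iii) follows from Lemma~\ref{quad}. Now restrict the
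norm to the span of the $x_t$.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{universal}}\label{proofs}

Let $X$ be the completion of the space in Proposition~\ref{space}. It is
separable and has type~2. The inclusion into $C(\Delta)$ extends to a
bounded operator on $X$, and we write $x(k)$ for the value at $k$ of the
image of $x$. Put
\[ Y_\theta=\{x\in X:x(k)=0\text{ for all }k\in\Delta_\theta\},
   \qquad X_\theta=X/Y_\theta . \]

Let $Z$ be a Banach space. Each element $u$ of the projective tensor
product $Z^*\widehat\otimes_\pi X$ can be written as
$\sum z_i^*\otimes x_i$ with $\sum\|z_i^*\|<\infty$ and $x_i\to0$. It
acts on bounded operators $S:X\to Z$ by
$\langle u,S\rangle=\sum z_i^*(Sx_i)$, and this action is continuous for
uniform convergence on compact sets. Both theorems come from the next
statement.

\begin{prop}\label{trace}
Let $Z$ be a Banach space not containing $\ell_1$, let
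$\theta\in\{0,1\}^{\N}$, and let $U:X\to Z$ be a bounded operator with
$\sup_{k\in\Delta_\theta}|x(k)|\le C\|Ux\|$ for some $C$ and all $x$.
Then there is $u\in Z^*\widehat\otimes_\pi X$ such that
\begin{itemize}
\item[(i)] $\langle u,U\rangle=1$;
\item[(ii)] $\langle u,S\rangle=0$ if $S$ is compact;
\item[(iii)] $\langle u,S\rangle=0$ if $S$ vanishes on $Y_{\theta'}$ for
some $\theta'\ne\theta$.
\end{itemize}
\end{prop}

\begin{proof}
Write $\mu=\mu_\theta$. Since $L_\infty(\mu)$ is injective, the map
$Ux\mapsto x|_{\Delta_\theta}$ extends to a bounded operator
$V:Z\to L_\infty(\mu)$. We identify the algebraic tensor product
$Z^*\otimes X$ with the finite rank operators from $Z$ to $X$, and define
$u_n\in Z^*\otimes X$ by
\[ u_n(z)=\int(Vz)(k)\,x_{k|n}\,d\mu(k). \]
Then $\langle u_n,S\rangle=\sum_{t\in T_n}\int_{[t]}VSx_t\,d\mu$. Hence
\begin{equation}\label{pair}
 \langle u_n,U\rangle=1,\qquad
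 |\langle u_n,S\rangle|\le\|V\|\int\|Sx_{k|n}\|\,d\mu(k).
\end{equation}

We claim that $(u_n)$ is Cauchy in the projective norm. If not, there are
$\delta>0$ and positive integers $n_j$, with $n_{j+1}\ge n_j+2$, such
that $\|u_{n_j}-u_{n_{j+1}}\|_\pi>\delta$ for all $j$. In the notation of
Lemma~\ref{random},
\[ u_{n_j}-u_{n_{j+1}}=v_j^1+v_j^2,\qquad
   v_j^e(z)=\int(Vz)(k)\,y_j^e(k)\,d\mu(k). \]
It is enough to show that $\|v_j^e\|_\pi\to0$ for each $e$. By
\eqref{average},
\[ v_j^e=\sum_f\zeta_{j,f}\otimes f,\qquad
 \zeta_{j,f}(z)=\E\bigl[\one_{\{f_j=f\}}\chi_j(\sigma)
 (Vz)(\kappa(\sigma))\bigr], \]
where $f$ runs over the finitely many values of $f_j$. All of these have
norm at most one.

Choose a separable closed subspace $Z_0\subset Z$ which norms each of the
countably many functionals $\zeta_{j,f}$. There are $z_k^*\in Z_0^*$,
$k\in\Delta_\theta$, with $\|z_k^*\|\le\|V\|$, such that
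$k\mapsto z_k^*(z)$ is a Borel representative of $Vz$ for every
$z\in Z_0$. (Choose representatives on a countable dense rational
subspace, and let $z_k^*=0$ on the null set where they fail to be linear
or to obey this bound.) Consider the random operator
\[ R:Z_0\to L_2(\{0,1\}^{\N}),\qquad (Rz)(\sigma)=z^*_{\kappa(\sigma)}(z). \]
By Rosenthal's theorem \cite{r}, every bounded sequence in $Z_0$ has a
weakly Cauchy subsequence. The image of that subsequence under $R$
converges pointwise and boundedly, and so in $L_2$. Thus every
realization of $R$ is compact.

A given character equals $\chi_j$ with probability at most $2^{-j}$. By
the Borel--Cantelli lemma, almost surely each character occurs only
finitely often in $(\chi_j)$, and then $\chi_j\to0$ weakly in $L_2$.
Hence $\|R^*\chi_j\|\to0$ almost surely. By dominated convergence,
\[ \|v_j^e\|_\pi\le\sum_f\|\zeta_{j,f}\|
   \le\sum_f\E\bigl[\one_{\{f_j=f\}}\|R^*\chi_j\|\bigr]
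   =\E\|R^*\chi_j\|\longrightarrow0 . \]
This proves the claim. Let $u=\lim u_n$. Then (i) follows from
\eqref{pair}.

Let $m_n$ be the number of cylinders of level $n$ which meet
$\Delta_\theta$. For $x^*\in X^*$, the integral
$\int|x^*(x_{k|n})|\,d\mu$ is the value of $x^*$ at a vector
$m_n^{-1}\sum\pm x_t$, the sum being over these cylinders. By
Proposition~\ref{space}(iii) it is at most $C\|x^*\|m_n^{-1/2}$, which
tends to zero. If $S$ is compact and $\delta>0$, then there are finitely
many $x_i^*$ with $\|Sx\|\le\delta\|x\|+\sum_i|x_i^*(x)|$ for all $x$.
The $x_t$ are bounded in $X$, so $\int\|Sx_{k|n}\|\,d\mu\to0$, and (ii)
follows from \eqref{pair}.

Finally, if $\theta'|n\ne\theta|n$, then $x_{k|n}\in Y_{\theta'}$ for all
$k\in\Delta_\theta$. So (iii) also follows from \eqref{pair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $U:X\to Z$ be an isomorphic embedding, and suppose that $Z$ does not
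contain $\ell_1$. Take $u$ from Proposition~\ref{trace}, for any
$\theta$. If a net of compact operators $S_\gamma$ on $Z$ converged to
the identity uniformly on compact sets, we would have
$0=\langle u,S_\gamma U\rangle\to\langle u,U\rangle=1$. So $Z$ fails the
compact approximation property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{universal}]
Let $Z$ be a separable space not containing $\ell_1$, and let $\Theta$ be
the set of $\theta$ for which $X_\theta$ embeds into $Z$. For
$\theta\in\Theta$ let $U_\theta:X\to Z$ be the quotient map onto
$X_\theta$ followed by an embedding of norm one. Restriction to
$\Delta_\theta$ factors through $X_\theta$, so Proposition~\ref{trace}
applies to $U_\theta$. It gives $u_\theta$ with
$\langle u_\theta,U_\theta\rangle=1$ and
$\langle u_\theta,U_{\theta'}\rangle=0$ for $\theta'\ne\theta$.

Give the set of contractions from $X$ to $Z$ the topology of pointwise
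convergence. It is homeomorphic to a subset of $Z^{\N}$, so it is
separable and metrizable. Each $u_\theta$ is continuous on it. Thus the
$U_\theta$ are distinct and form a discrete subset, and $\Theta$ is
countable. The last assertion follows because type~2 passes to quotients.
\end{proof}

\section{Final remarks}

Theorem~\ref{main} forces $\ell_1$ into the larger space. One cannot
force $c_0$, or even $\ell_\infty^n$'s. This follows from a simple
amalgamation, which may well be known.

\begin{prop}
Every separable Banach space $Y$ of nontrivial type embeds into a
separable space of finite cotype with the bounded approximation property.
\end{prop}

\begin{proof}
Let $\{0\}=E_0\subset E_1\subset\cdots$ be finite dimensional subspaces
with dense union, and let $\pi_n:Y\to Y/E_n$ be the quotient maps. Using
finite norming sets for the $E_n$, choose decreasing closed subspaces
$H_n$ of finite codimension with $\|y\|\le3\|\pi_ny\|$ for $y\in H_n$.
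Let $Z$ be the quotient of $(\sum_{n\ge0}Y/E_n)_{\ell_1}$ by the closed
span of the vectors $\pi_0y-\pi_ny$, where $n\ge1$ and $y\in H_n$. Since
$\|y-\sum y_n\|+\sum\|\pi_ny_n\|\ge\|y\|/3$ for $y_n\in H_n$, the map
$\pi_0$ embeds $Y$ into $Z$.

Let $R_m$ send $\pi_ny$ to $\pi_{\max(m,n)}y$. This contraction preserves
the subspace which was factored out, so it acts on $Z$. It tends to zero
pointwise as $m\to\infty$. The operator $\mathrm{Id}-R_m$ on $Z$ vanishes
on the summands with $n\ge m$, and on $\pi_nH_m$ for $n<m$, so it has
finite rank. Thus $Z$ has the bounded approximation property.

The space $Z/Y$ is the $\ell_1$-sum of the quotients $Y/(E_n+H_n)$,
$n\ge1$. These have a common nontrivial type with a common constant, and
hence a common finite cotype with a common constant. So $Z/Y$ has finite
cotype, as does $Y$. A space has finite cotype exactly when its
ultrapowers do not contain $c_0$ \cite{mp}, and not containing $c_0$ is a
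three space property. Therefore $Z$ has finite cotype.
\end{proof}

The space $X$ has finite cotype, but we have made no attempt to control
the exponent. By Kwapie\'n's theorem it cannot be~2.

\begin{q}
Can the space in Theorem~\ref{main} be chosen to have type~$2$ and
cotype~$q$ for every $q>2$?
\end{q}

\begin{thebibliography}{ELP}

\bibitem[AD]{ad} S.A. Argyros and P. Dodos, \emph{Genericity and
amalgamation of classes of Banach spaces}, Adv. Math. \textbf{209} (2007).

\bibitem[B]{b} J. Bourgain, \emph{On convergent sequences of continuous
functions}, Bull. Soc. Math. Belg. \textbf{32} (1980).

\bibitem[D]{d} P. Dodos, \emph{Quotients of Banach spaces and
surjectively universal spaces}, Studia Math. \textbf{197} (2010);
arXiv:1006.2665.

\bibitem[DF]{df} P. Dodos and V. Ferenczi, \emph{Some strongly bounded
classes of Banach spaces}, Fund. Math. \textbf{193} (2007);
arXiv:math/0605475.

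\bibitem[E]{e} P. Enflo, \emph{A counterexample to the approximation
problem in Banach spaces}, Acta Math. \textbf{130} (1973).

\bibitem[ELP]{elp} P. Enflo, J. Lindenstrauss and G. Pisier, \emph{On the
``three space problem''}, Math. Scand. \textbf{36} (1975).

\bibitem[J]{j} R.C. James, \emph{Nonreflexive spaces of type 2}, Israel
J. Math. \textbf{30} (1978).

\bibitem[JO]{jo} R. Judd and E. Odell, \emph{Concerning the Bourgain
$\ell_1$ index of a Banach space}, Israel J. Math. \textbf{108} (1998);
arXiv:math/9606209.

\bibitem[KP]{kp} N.J. Kalton and N.T. Peck, \emph{Twisted sums of
sequence spaces and the three space problem}, Trans. Amer. Math. Soc.
\textbf{255} (1979).

\bibitem[MP]{mp} B. Maurey and G. Pisier, \emph{S\'eries de variables
al\'eatoires vectorielles ind\'ependantes et propri\'et\'es
g\'eom\'etriques des espaces de Banach}, Studia Math. \textbf{58} (1976).

\bibitem[OS]{os} E. Odell and Th. Schlumprecht, \emph{A universal
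reflexive space for the class of uniformly convex Banach spaces}, Math.
Ann. \textbf{335} (2006).

\bibitem[PX]{px} G. Pisier and Q. Xu, \emph{Random series in the real
interpolation spaces between the spaces $v_p$}, Lecture Notes in Math.
\textbf{1267}, Springer, 1987.

\bibitem[R]{r} H.P. Rosenthal, \emph{A characterization of Banach spaces
containing $\ell^1$}, Proc. Nat. Acad. Sci. U.S.A. \textbf{71} (1974).

\bibitem[S]{s} Th. Schlumprecht, \emph{On Zippin's embedding theorem of
Banach spaces into Banach spaces with bases}, Adv. Math. \textbf{274}
(2015); arXiv:1408.3311.

\bibitem[Sh]{sh} A. Shamir, \emph{How to share a secret}, Comm. ACM
\textbf{22} (1979).

\bibitem[Z]{z} M. Zippin, \emph{Banach spaces with separable duals},
Trans. Amer. Math. Soc. \textbf{310} (1988).

\end{thebibliography}

\end{document}
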